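\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\vskip2mm\noindent{\bf #1}}

\title[Uniqueness of tangent cones with quadratic singularities]{Uniqueness of tangent cones\\ with quadratic singularities}
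\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first thing that one would like to know about a singular point of an area-minimizing hypersurface is whether it has just one tangent cone. This has been known since the early 1980s when some tangent cone has a smooth link. For singular links, it has been known only for certain cylinders. We prove it whenever the link has isolated singularities modeled on quadratic cones, with no assumption of symmetry or integrability. In $\RR^9$, the first dimension where the problem is open, this covers every tangent cone unless $\RR^8$ contains a singular minimizing cone other than the two known ones.
\end{abstract}

\maketitle

\section{Introduction}

We prove that an area-minimizing hypersurface has only one tangent cone at any point where some tangent cone has quadratic singularities away from its vertex. The cone can have any number of singular rays, in any position, and nothing is assumed about its Jacobi fields. The same holds for tangent cones at infinity.

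The proof rests on two \L ojasiewicz inequalities. One is for hypersurfaces near the cone. The other is finite dimensional, but it is for functions that are not analytic. These appear because a singularity of the link can open up into a small neck, and area is not analytic in the size of the neck.

\subsection{Tangent cones}

Throughout, a minimizing hypersurface $M\subset\RR^{n+1}$ is the boundary of a set of locally least perimeter. Its tangent cones at the origin are the subsequential limits of $M_t=\e^tM$ as $t\to\infty$. If $M$ is entire, the limits as $t\to-\infty$ are its tangent cones at infinity. The basic singular examples are among the quadratic cones
\[
 C_{p,q}=\{(x,y)\in\RR^{p+1}\times\RR^{q+1}\ :\ q|x|^2=p|y|^2\}\,,\qquad p,q\geq1\,.
\]
We say that a minimizing cone $\bC\subset\RR^{n+1}$ has \emph{quadratic singularities} if, at each singular point other than the vertex, some tangent cone is a rotation of a $C_{p,q}\times\RR$. The link $\Sigma=\bC\cap\Sph^n$ then has finitely many singular points.

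\begin{Thm}\label{t:main}
Let $M\subset\RR^{n+1}$ be a minimizing hypersurface. If a tangent cone of $M$ at a point has quadratic singularities, then it is the only tangent cone at that point. If $M$ is entire, then the same is true at infinity.
\end{Thm}

In $\RR^9$, every singular point of every link is modeled on a minimizing cone in $\RR^8$. This gives the following:

\begin{Cor}\label{c:nine}
If uniqueness fails for a minimizing hypersurface in $\RR^9$, at a point or at infinity, then every tangent cone there has a singular ray modeled on a minimizing cone in $\RR^8$ that is not quadratic. If $C_{3,3}$ and $C_{2,4}$ are the only singular minimizing cones in $\RR^8$, then all tangent cones in $\RR^9$ are unique and only finitely many densities occur.
\end{Cor}

No other singular minimizing cone in $\RR^8$ is known. Whether one exists is an open problem that we do not address. Thus the corollary reduces uniqueness in $\RR^9$ to that classification; it requires no classification of the cones in $\RR^9$ themselves.

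Uniqueness for smooth links was proven by Allard--Almgren, \cite{AA}, when the link is integrable, and by Simon, \cite{S1}, in general. This settles the problem in $\RR^8$. Simon, \cite{S3}, later treated a class of cylinders $C\times\RR^k$ whose Jacobi fields of degree one come from rotations. That hypothesis fails for $C_{3,3}\times\RR$ and $C_{2,4}\times\RR$, which were done by Sz\'ekelyhidi, \cite{Sz}, and Firester--Tsiamis--Wang, \cite{FTW}. Lihn, \cite{Lih}, and Huang--Zhao, \cite{HZ}, have since replaced $\RR$ by $\RR^k$, and their results hold for stationary varifolds. In higher codimension, Y. Li, \cite{Li}, proved uniqueness for a class of integrable special Lagrangian cones with immersed links.

The proofs in \cite{Sz}, \cite{FTW}, \cite{Lih}, \cite{HZ} and \cite{Li} all compute an obstruction to smoothing the link and show that it is not zero. For an unknown link there is nothing to compute, and the obstruction could vanish to every order. Most of our work goes into allowing this.

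\subsection{A discrete \L ojasiewicz inequality}

Let $\log_\ell$ be the $\ell$-th iterate of the logarithm. Fix an increasing concave function $\omega_\ell$ on $[0,\infty)$ with $\omega_\ell(0)=0$ and
\[
 \omega_\ell(x)=x\,\log_1(1/x)\cdots\log_{\ell-1}(1/x)\,\big(\log_\ell(1/x)\big)^2
\]
for small $x>0$. The point of this choice is that $1/\omega_\ell$ is integrable at zero.

Set $\Theta(t)=n\Area(M_t\cap B_1)$, which is the area of the link when $M$ is a cone. The monotonicity formula says that
\begin{equation}\label{e:mono}
 \Theta(t)-\Theta(t')=n\int_{M\cap\{\e^{-t'}<|x|<\e^{-t}\}}\frac{|x^\perp|^2}{|x|^{n+2}}\,.
\end{equation}
Given an interval $I=[t_1,t_2]$ with integer end points, define for integers $j\in I$
\[
 \delta_j^2=\Theta(j-2)-\Theta(j+2)\ \text{ if }t_1<j<t_2\,,\qquad \delta_{t_1}=\delta_{t_2}=1\,,\qquad
 \Delta_j=\max_{i}\,\e^{-|i-j|}\delta_i\,.
\]
Let $d(M,M')$ be the volume in $\{1/\e<|x|<\e\}$ of the symmetric difference of the sets that $M$ and $M'$ bound.

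\begin{Thm}\label{t:discrete}
If $\bC$ has quadratic singularities, then there exist $\ell$, $C$ and $\epsilon_*>0$ with the following property. If $M$ is minimizing in the ball of radius $\e^{3-t_1}$ and $d(M_t,\bC)\leq\epsilon_*$ for all $t\in I$, then for each integer $j\in I$
\[
 \omega_\ell\big(|\Theta(j)-\Area(\Sigma)|\big)\leq C\,\Delta_j\,.
\]
\end{Thm}

Inequalities of this type, where the gradient is replaced by the drop in the monotone quantity across a range of scales, were used by Colding--Minicozzi, \cite{CM}, for cylindrical singularities of mean curvature flow, and in \cite{Sz}.

\subsection{A \L ojasiewicz inequality for Dulac functions}

If a neck has size $\e^{-T}$, then the area has an expansion in the terms $\e^{-\gamma T}T^j$. The exponents can be irrational and the series may diverge. A priori, a remainder like $\exp(-\e^T)\sin(\e^T)$ could then create infinitely many critical values. We rule this out by making $T$ complex.

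For $K\geq2$, set $\Omega_K=\{T\in\mathbb{C}:\Re T>K\log(2+|T|)\}$. A \emph{Dulac function} of $(a,T_1,\dots,T_k)$ is a bounded holomorphic function $F$ on some $\{|a|<1/K\}\times\Omega_K^k$ that is real at real points and has the following property. For each $i$ and $N$, there is a finite sum with $\gamma>0$ and integers $j\geq0$ so that
\begin{equation}\label{e:dulac}
 F=F_0+\sum\e^{-\gamma T_i}\,T_i^j\,F_{\gamma j}+O(|\e^{-NT_i}|)
\end{equation}
on a domain of the same kind, where $F_0$ and $F_{\gamma j}$ are Dulac functions of the variables other than $T_i$. When $k=0$, these are the real analytic functions.

\begin{Thm}\label{t:dulac}
Let $f$ and $g=(g_1,g_2,\dots)$ be finitely many Dulac functions of $(a,T)$, where $a\in\RR^d$ and $f\to0$ as $(a,T)\to(0,\infty)$. Let $Z$ be the real zero set of $g$. Suppose that $\mu:Z\to\RR^d$ satisfies $df=\mu\cdot da$ along every real analytic curve in $Z$. Then there exists $\ell$ so that $\omega_\ell(|f|)\leq|\mu|$ on $Z$ near $(0,\infty)$.
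\end{Thm}

A function of one variable with these properties is determined by its expansion. This is Ilyashenko's key observation in his work on limit cycles, \cite{I}; see \cite{GKS} for a later development. Kaiser--Rolin--Speissegger, \cite{KRS}, proved o-minimality for a class in several variables without the factors $T_i^j$, and Kurdyka, \cite{K}, proved a gradient inequality in every o-minimal structure. We cannot avoid the factors $T_i^j$, and we prove Theorem \ref{t:dulac} directly.

\vskip2mm
Section \ref{s:dulac} proves Theorem \ref{t:dulac}. Sections \ref{s:neck} and \ref{s:links} construct almost minimal links whose area is a Dulac function. Section \ref{s:dist} compares $M$ with the cones over these links, and Section \ref{s:unique} proves uniqueness. Constants $C$ and $c>0$ may differ between occurrences.

\section{The gradient inequality for Dulac functions}\label{s:dulac}

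In this section, we prove Theorem \ref{t:dulac}. Given a sequence where it fails, we will find coordinates in which $g$ vanishes identically and $f$ is essentially a monomial. The coordinates are related to the transbases of \cite{vdH}, and the changes of variables are of the kind used in \cite{RSW}.

We need the Phragm\'en--Lindel\"of principle in the following form. If $h$ is holomorphic on $\{\Re z>0\}$, $|h|\leq B$, and $h=O(\e^{-Nz})$ on the real axis, then
\begin{equation}\label{e:PL}
 |h(z)|\leq B\,\e^{-N\Re z}\,.
\end{equation}
In particular, $h=0$ if this holds for every $N$.

\subsection{Charts}

The following definitions are by induction on $q$. A \emph{chart} $V$ of height $q$ has variables $\beta=(\beta_1,\beta_2,\dots)$, finite in number, and $L_1,\dots,L_q$. Set $L_0=1$ and $b_j=\e^{L_j}$, and let $V_j$ be the chart obtained by dropping $L_{j+1},\dots,L_q$. A \emph{monomial} is a product $b_1^{\alpha_1}\cdots b_q^{\alpha_q}$ with real exponents. Its \emph{level} is the last $j$ with $\alpha_j\neq0$, and it is \emph{large} or \emph{small} according as this $\alpha_j$ is positive or negative.

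Each index $j\geq1$ is either \emph{free} or \emph{bound}. The \emph{coordinates} of $V$ are $\beta$ and the free $L_j$. A bound variable is determined by a \emph{tie}
\[
 L_j=\mm_j\,u_j\,,
\]
where $\mm_j$ is a large monomial of $V_{j-1}$ and $u_j$ is a unit of $\cR(V_{j-1})$ with positive limit; these terms are defined below. Let $\cN_K$ be the set of complex points where the ties are defined and
\[
 \max_i|\beta_i|<1/K\,,\qquad \Re L_j>K\Re L_{j-1}\quad(1\leq j\leq q)\,.
\]
A sequence of real points is \emph{admissible} if it is eventually in every $\cN_K$. We require each chart to have such a sequence.

Set $\rho_j=L_j/L_{j-1}$. Let $P_K$ be the set of real points with $\max|\beta_i|<1/K$ where all of the free $\rho_j$ lie in a common interval $[s,2s]$ with $s\geq s_K$.

\begin{Lem}\label{l:connected}
If $K$ and $s_K$ are large, then one component $U_K$ of $\cN_K$ contains both $P_K$ and the tail of every admissible sequence.
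\end{Lem}

\begin{proof}
If $j$ is bound, let $j'$ be the previous bound index, taking $j'=0$ and $\mm_0=1$ if there is none. Then $\rho_j$ is comparable to
\begin{equation}\label{e:rho}
 \frac{\mm_j/\mm_{j'}}{\prod_{j'<l<j}\rho_l}\,.
\end{equation}
The numerator is a large monomial since there is an admissible sequence. On $P_K$, induction on $j$ shows that it is at least $b_1^c\geq\e^{cs}$, while the denominator is at most $(2s)^q$. Thus the connected set $P_K$ lies in $\cN_K$.

Given a point of an admissible sequence, let $s$ be its smallest free $\rho_l$. Lower the free $\rho_l$ to $s$ one at a time, starting with the highest index. While $\rho_l$ is being lowered, consider a bound $j>l$. If the numerator in \eqref{e:rho} has level below $l$, then it is unchanged and the denominator does not increase. Otherwise, the numerator is at least $b_l^c$ and the denominator is at most $L_l^{q+1}$. By induction on $j$, every $\rho_j$ tends to infinity uniformly along these paths, and the paths end in $P_K$.
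\end{proof}

For $q=0$, let $\cR(V)$ be the ring of convergent real power series in $\beta$. For $q\geq1$, it consists of the holomorphic functions $h$ on some $U_K$, real at real points, so that for every $N$ there is a finite sum
\[
 h=\sum_{\gamma\in\RR}b_q^{-\gamma}\,h_\gamma+O(|b_q|^{-N})\,,\qquad h_\gamma\in\cR(V_{q-1})\,.
\]
Each estimate is only required on some $U_K$, and functions that agree on some $U_K$ are identified. We write $h\to c$ for uniform convergence on $U_K$ as $K\to\infty$. An element is a \emph{unit} if it has a nonzero limit, and is \emph{normal} if it is a monomial times a unit.

Every element of $\cR(V_{q-1})$ is bounded by a power of $|b_{q-1}|$ and, thus, by any positive power of $|b_q|$. Applying this and the Cauchy estimate to the ties gives, by induction on $q$:
\begin{itemize}
\item[($\star$)] Given $K$, there exist $K'$ and $C$ so that the coordinate polydisc of radius $|b_{q-1}|^{-C}$ about any point of $U_{K'}$ lies in $U_K$, and no $L_j$ varies by more than one on it.
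\end{itemize}
It follows that $\cR(V)$ is closed under coordinate derivatives, and that the derivatives of an element that is $O(|b_q|^{-c})$ are $O(|b_q|^{-c/2})$.

\subsection{Expansions determine functions}

\begin{Pro}\label{p:qa}
If $q\geq1$ and $h\in\cR(V)$ is $O(|b_q|^{-N})$ for every $N$, then $h=0$.
\end{Pro}

We first record two consequences, valid once the proposition is known for $V_1,\dots,V_q$. Taking the first nonzero term at each level, every nonzero $h$ has the form
\begin{equation}\label{e:lead}
 h=\mm\,\big(h_*(\beta)+O(|b_1|^{-c})\big)\,,
\end{equation}
where $\mm$ is a monomial and $h_*$ is a nonzero power series. If $h$ is bounded, then testing on $P_K$ shows that $\mm$ is not large. Hence
\begin{equation}\label{e:trunc}
 h=h_0+O(|b_q|^{-c})\,,\qquad h_0\in\cR(V_{q-1})\ \text{bounded}\,,
\end{equation}
and $h$ and $h_0$ have the same limit.

\begin{proof}[Proof of Proposition \ref{p:qa}]
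{\bf Step 1: One coordinate.}
Suppose that $L_1$ is the only coordinate. We use induction on $q$; the case $q=1$ is \eqref{e:PL}. For $q>1$, let $i<q$ be the level of $\mm_q$. By \eqref{e:lead}, every nonzero element of $\cR(V_i)$ is normal. Hence, for $l<i$, the derivative $dL_l/dL_i$ is a monomial times a function with a nonzero limit. By l'H\^opital's rule, this monomial is small. We can therefore use $z=L_i$ as the coordinate and integrate in the imaginary direction from the real axis. For any $B$ and $K$, this gives a half-strip
\[
 H=\{\Re z>R\,,\ |\Im z|<B\}
\]
in $U_K(V_i)$ on which $\Im L_l\to0$ for $l<i$ as $\Re z\to\infty$.

For $j>i$, the level of $\mm_j$ is at most $i$ since $L_j\leq L_q$ at real points. Truncating $u_j$ by \eqref{e:trunc} gives $\tilde L_j\in\cR(V_i)$ with $L_j-\tilde L_j\to0$. Fix $K$ so that $h$ is bounded on $U_K$ and these differences are at most one. Set $\tilde L_i=z$ and
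\[
 \phi_j=\tilde L_j-K\tilde L_{j-1}-K-1\,,\qquad i<j\leq q\,.
\]
A point of $H$ where every $\Re\phi_j$ is positive lifts to a point of $\cN_K(V)$.

Let $\phi$ be either $\phi_j$ or $\phi_q/\phi_j$, with $i<j<q$. We claim that $d\log\phi/dz$ has positive real part on $H$ if $R$ is large. If $i=1$, this is clear since $\phi=\e^{\alpha z}(c+o(1))$ with $\alpha>0$. If $i>1$, then the derivative is a quotient of nonzero elements of $\cR(V_i)$, so it is $\mm\,(c'+o(1))$ with $c'\ne0$. On the real axis, $\log\phi$ tends to $+\infty$ and is $O(z)$. Therefore, $c'>0$ and $\mm$ does not involve $b_i$. Thus $\arg\mm\to0$ on $H$, giving the claim.

The claim implies that $\arg\phi_j$ lies between $0$ and $\arg\phi_q$. Moreover, $d\log\phi_q/dz$ tends to a positive constant. If $B$ is large, then $\phi_q$ maps a subdomain of $H$ conformally onto a half-plane $\{\Re\phi_q>R'\}$, and every $\Re\phi_j$ is positive there. On this half-plane, $h$ is bounded, and it decays faster than any exponential along the real axis. Hence $h=0$ by \eqref{e:PL}.

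\step{Step 2: The general case.}
Fix $\kappa_j\in(1,2)$ and a real vector $\kappa'$ with $|\kappa'|<1$. Introduce a free variable $\log s$ below $L_1$, and set $\beta=\kappa'/s$ and $L_j=\kappa_j\,s\,L_{j-1}$ for each free $j$. By Lemma \ref{l:connected}, this defines a chart with one coordinate. Substituting term by term, $\cR(V)$ maps into its ring. By Step 1, $h$ vanishes on the corresponding real curve in $P_K$. These curves fill an open set of real points as the constants vary, so $h=0$.
\end{proof}

\subsection{Changes of variables}

From now on, $\beta$ will also denote a single $\beta_i$. We say that it is \emph{inactive} if no tie depends on it, and then $V^-$ denotes the chart without it.

\begin{Lem}\label{l:subst}
Suppose that $\beta$ is inactive and $h\in\cR(V)$.
\begin{enumerate}
\item If $\phi\in\cR(V^-)$ and $\phi\to0$, then $h|_{\beta=\phi}\in\cR(V^-)$.
\item If $h\to0$ and $\partial_\beta h$ is a unit, then $h|_{\beta=\phi}=0$ for some such $\phi$.
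\end{enumerate}
In particular, units are invertible and exponentials of bounded elements are units.
\end{Lem}

\begin{proof}
We use induction on $q$. For (1), expand $h$ in $b_q$ and apply Taylor's formula to the coefficients about $\beta=\phi_0$, where $\phi_0$ is given by \eqref{e:trunc}. For (2), the implicit function theorem gives a holomorphic solution $\phi\to0$. By induction, $h_0=0$ has a solution $\phi_0$. Starting from $\phi_0$, the iteration $\psi\mapsto\psi-h(\psi)/\partial_\beta h_0(\phi_0)$ stays in $\cR(V^-)$ by (1), and each step reduces the distance to $\phi$ by a factor $O(|b_q|^{-c})$. This gives the expansion of $\phi$.
\end{proof}

Fix an admissible sequence; we will pass to subsequences freely. A \emph{refinement} is a finite succession of the following changes. Each is made on some $V_j$ and is then substituted into the ties above level $j$.
\begin{itemize}
\item[(R1)] Make a real linear change of coordinates that are inactive in $V_j$. Or, if $\beta$ is inactive in $V_j$, set $\beta=\phi+\mm\tilde\beta$. Here $\phi\in\cR(V_j^-)$, $\phi\to0$, $\mm$ is a monomial of $V_j$ that is not large, and $\tilde\beta\to0$ along the sequence.
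\item[(R2)] Suppose that $\beta=O(b_j^{-2c})$ along the sequence. Define $\tilde b_1,\dots,\tilde b_j$ by putting $\beta=0$ in the ties of $V_j$, and then set $\beta=\tilde b_j^{-c}\tilde\beta$. The new coordinate $\tilde\beta$ is inactive in the new $V_j$.
\end{itemize}
These changes map the old ring into the new one, and preserve limits and normal elements. Above level $j$, this is seen term by term. On $V_j$, it follows for (R1) from Lemma \ref{l:subst}. For (R2), ($\star$) shows that the Taylor series in $\beta$ gives an expansion in $\tilde b_j$. Applying this to the ties shows that $b_l/\tilde b_l$ is a unit with limit one.

Given a sequence of positive numbers $x$, divide it by a power of $b_j$ whenever $|\log x|$ is comparable to $L_j$, working downwards from $j=q$. Along a subsequence, this gives a monomial $\mm$ so that either
\begin{equation}\label{e:dich}
 x=\mm\,(c+o(1))\qquad\text{or}\qquad x=\mm\,w^{\pm1}\,,
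\end{equation}
where $w\to\infty$ and each $(\log w)/L_j$ tends to $0$ or $\infty$. We call $\beta$ \emph{exceptional} if it vanishes along the sequence or if $|\beta|$ is of the second kind.

\begin{Pro}\label{p:normal}
Given $h\in\cR(V)$, there is a refinement in which either $h$ is zero or normal, or some $\beta_i$ is exceptional.
\end{Pro}

\begin{proof}
We use induction on the total number of variables, which refinements preserve. If $q=0$, then either $h$ is constant or there is a $\beta_i$, and it is exceptional. Suppose that $q\geq1$, $h\neq0$, and no exceptional coordinate of $V$ appears below.

\step{Step 1: Making a derivative normal.}
Let $u$ be a list of inactive coordinates that are $O(b_q^{-c})$ along the sequence; initially, it is empty. By Proposition \ref{p:qa}, $h=b_q^{-\gamma}(h_\gamma+O(|b_q|^{-c}))$ with $h_\gamma\ne0$. Let $P(u)$ be the first nonzero homogeneous term in the Taylor series of $h_\gamma$ in $u$, and let $\nu$ be its degree.

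The coefficients of $P$ belong to the chart $V_{q-1}$ with $u$ removed. By induction, we can make each of them zero or normal, unless some $\beta$ becomes exceptional for this smaller chart. Since $\beta$ is not exceptional for $V$, it is then comparable to a small monomial of level $q$. In that case, apply (R2) with $j=q$, add $\tilde\beta$ to the list, and start again. The list can grow only finitely many times, so we may assume that the coefficients are zero or normal. Substituting $u=b_q^{-c'}\tilde u$ with $c'>0$ small gives
\[
 h=b_q^{-\gamma-\nu c'}\,\big(P(\tilde u)+O(|b_q|^{-c'/2})\big)\,.
\]
If $\nu=0$, then $h$ is normal. Otherwise, after a generic linear change of $\tilde u$, there is an inactive $\beta$ so that $\partial_\beta^\nu h$ is normal.

\step{Step 2: Integrating.}
We show that if $\partial_\beta G$ is normal, then $G$ can be made normal by refining $V^-$ and by substitutions $\beta=\phi+\mm\tilde\beta$. These only multiply $\partial_\beta$ by a monomial, so the proposition follows by taking $G=\partial_\beta^{\nu-1}h,\dots,h$ in turn.

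Dividing by a monomial, we can assume that $\partial_\beta G\to c_1\neq0$. Thus
\[
 G=G|_{\beta=0}+\beta\,(c_1+o(1))\,.
\]
By induction, we can make $G|_{\beta=0}$ zero or normal. If it does not tend to zero, then $G$ is normal. If it does, then Lemma \ref{l:subst} lets us translate $\beta$ so that $G|_{\beta=0}=0$. Since $\beta$ is not exceptional, we can substitute $\beta=\mm\,(c_2+\tilde\beta)$ with $c_2\ne0$. Then $G/\mm\to c_1c_2$.
\end{proof}

An exceptional coordinate can be removed. If it vanishes along the sequence, set it equal to zero. Otherwise, $|\beta|=\mm w^{\pm1}$. Insert $\log w$ as a new free variable, in the position given by its size, and let $j$ be the level of the small monomial $\mm w^{\pm1}$. Proceed as in (R2), but substitute $\beta=\pm\tilde\mm w^{\pm1}$, where $\tilde\mm$ is $\mm$ written in the $\tilde b_l$. This changes the sequence of values of $w$ only by a factor that tends to one. Since the number of $\beta_i$'s drops each time, we get:

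\begin{Cor}\label{c:normal}
After a change of chart, any finitely many given elements of $\cR(V)$ are zero or normal.
\end{Cor}

\subsection{The proof of Theorem \ref{t:dulac}}

\begin{proof}[Proof of Theorem \ref{t:dulac}]
Suppose not. Since $\omega_{\ell+1}/\omega_\ell\to0$ at zero, there is a sequence in $Z$ tending to $(0,\infty)$ along which, for each fixed $\ell$, we eventually have
\begin{equation}\label{e:fail}
 |\mu|<\omega_\ell(|f|)\,.
\end{equation}

\step{Step 1: A chart containing the sequence.}
Along a subsequence, $T=\sum S_lv_l+T_*+\beta'$, where $v_l$ and $T_*$ are fixed vectors, $\beta'\to0$, and $1\ll S_1\ll S_2\ll\cdots$. Start with the chart that has no variables, and consider each $S_l$ in turn. By \eqref{e:dich}, $S_l$ becomes a normal element after we add either a new $\beta_i$ or a new free variable. All of the $L_j$ so far are $o(S_l)$, so we can then add a bound variable on top with tie $S_l$. Finally, add $a$ and $\beta'$ as coordinates.

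The functions $T_i$ and $\e^{-T_i}$ are now normal, and $T_i$ lies in any given $\Omega_K$ on some $U_{K'}$. Every Dulac function lies in $\cR(V)$. To see this, use \eqref{e:dulac} for those $T_i$ that involve the largest $S_l$, and apply induction to the coefficients.

By Corollary \ref{c:normal}, we may assume that $f$ and the $g_i$ are zero or normal. Since $g$ vanishes along the sequence, it vanishes identically. By \eqref{e:fail}, $f$ is a small monomial times a unit.

\step{Step 2: A direction in which $f$ changes quickly.}
Let $j_0$ be the level of this monomial. If $j_s$ is bound, let $j_{s+1}$ be the level of $\mm_{j_s}$. This stops at a free index $j_r$, and $L_{j_s}$ is comparable to $\log_{s+1}(1/|f|)$ for $s\leq r$. Set $X=\partial/\partial L_{j_r}$. Applying \eqref{e:trunc} down to level $j_r$ and using ($\star$), every bounded element $h$ satisfies
\begin{equation}\label{e:Xh}
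 |Xh|\leq\e^{-cL_{j_r}}
\end{equation}
along the sequence.

We claim that $XL_{j_s}$ is comparable to $L_{j_s}\cdots L_{j_{r-1}}$ and that $XL_l=o(XL_{j_s})$ for $l<j_s$. This is clear for $s=r$; assume it for $s+1$. If $l\leq j_s$ is bound, then $\mm_l$ has level at most $j_{s+1}$. Differentiating the tie and using \eqref{e:Xh} gives $|XL_l|\leq C\,L_l\,XL_{j_{s+1}}$, with a matching lower bound when $l=j_s$. If $l$ is free, then $|XL_l|\leq1$. The claim follows. Consequently,
\[
 |Xf|\geq c\,|f|\,L_{j_0}\cdots L_{j_{r-1}}\geq c\,L_{j_r}^{-2}\,\omega_{r+1}(|f|)\,.
\]
The real integral curves of $X$ lie in $Z$, so $|Xf|\leq|\mu|\,|Xa|\leq C\,|\mu|\,\e^{-cL_{j_r}}$. This contradicts \eqref{e:fail} for $\ell=r+1$.
\end{proof}

\section{Opening a singularity into a neck}\label{s:neck}

In this section, we replace a neighborhood of one singular point of $\Sigma$ by a minimal neck of size $\e^{-T}$. Necks were glued into the link of $C_{3,3}\times\RR$ in \cite{Sz}. The new point is that the neck depends on $T$ as a Dulac function.

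\subsection{Quadratic cones}

Set $m=n-1$. Let $C\subset\RR^{m+1}$ be a minimizing quadratic cone with link $\Gamma$ and unit normal $\nn$. We use the following facts; see \cite{HS} and \cite{ES}.
\begin{itemize}
\item[(Q1)] If $-\Delta_\Gamma\phi=\Lambda\phi$, then $r^\gamma\phi$ is a Jacobi field when $\gamma(\gamma+m-2)=\Lambda-(m-1)$. For $\Lambda=0$, the roots satisfy $\gamma_-<\frac{2-m}{2}<\gamma_+<0$. The next two eigenvalues have larger roots $0$ and $1$, and these fields are exactly the translations and the rotations.
\item[(Q2)] The two sides of $C$ are foliated by the dilates of smooth minimizing hypersurfaces $S_\pm$, called \emph{leaves}. Near infinity, $S_\pm$ is the graph over $C$ of a radial function $\pm r^{\gamma_+}(1+o(1))$. Dilation gives a positive Jacobi field $\psi$ on $S_\pm$ that is comparable to $r^{\gamma_+}$.
\end{itemize}
We also use the standard linear theory on cylindrical ends, \cite{LM}, \cite{Me}. An elliptic operator is Fredholm on a weighted Sobolev space when the weight is not an indicial root. Its kernel is constant between roots, and its index jumps at a root by the multiplicity. We call a function on an end \emph{polyhomogeneous} if it has an asymptotic expansion to all orders in terms $\e^{\alpha s}s^j\phi(\omega)$, where $\omega\in\Gamma$ and $\alpha$ is real. If the coefficients and the right-hand side are polyhomogeneous, then so is the solution. All of this is uniform in holomorphic parameters. We work in $H^l$ for a fixed large $l$.

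Suppose that $C$ is the tangent cone of $\Sigma$ at $p$. Identify a neighborhood of $p$ in $\Sph^n$ with a ball in $\RR^{m+1}$ by central projection. The graph $\e^s(\omega+w(s,\omega)\,\nn)$ is minimal when
\begin{equation}\label{e:mse}
 \cL w\equiv w_{ss}+m\,w_s+\Delta_\Gamma w+2(m-1)\,w=Q(\e^{2s},w,\nabla w,\nabla^2w)\,.
\end{equation}
Here $Q$ is analytic, and each of its terms is at least quadratic in $w$ or is linear in $w$ with a factor $\e^{2s}$. The indicial roots of $\cL$ are the numbers $\gamma-1$ from (Q1). By (Q1) and \cite{AA} (see also \cite{ES}), $\Sigma$ is the graph near $p$ of some $u_0\in\e^{c_0s}H^l$. We take $c_0\in(0,1)$ below the first positive root.

Fix a very negative $s_0$. Let $\Pi$ be the projection onto the eigenfunctions of $\Gamma$ whose larger root $\gamma$ exceeds one. By separation of variables, $w\mapsto(\cL w,\Pi w(s_0))$ is invertible on $\e^{c_0s}H^l(\{s\leq s_0\})$. As in \cite{CHS}, the implicit function theorem gives solutions $u_\zeta$ of \eqref{e:mse} with $\Pi(u_\zeta-u_0)(s_0)=\zeta$, for small $\zeta\in\Pi H^{l-1/2}(\Gamma)$. They are holomorphic in $\zeta$. Iterating \eqref{e:mse} shows that they are polyhomogeneous.

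Set $\kappa_0=1-\gamma_+>1$. Writing $\sigma$ in place of $s$, the end of $S_\pm$ is likewise the graph of a polyhomogeneous function $v(\sigma)=\pm\e^{-\kappa_0\sigma}(1+o(1))$. Fix $\kappa\in(1,\kappa_0)$ with $\kappa>\kappa_0-c_0$.

\subsection{The necks}

Dulac functions with values in a Banach space, and with $a$ in a Banach space, are defined as before.

\begin{Pro}\label{p:neck}
For small $\zeta$ and $\lambda=\pm\e^{-\kappa_0T}$, there is a minimal hypersurface $N(\zeta,\lambda)$ near $p$ with boundary on $\{s=s_0\}$ and the following properties. Here $N(\zeta,0)$ is the graph of $u_\zeta$, and $\cC(\zeta,\lambda)=(w,w_s)|_{s=s_0}$ is the Cauchy data.
\begin{enumerate}
\item For each sign, $\cC$ and the area are Dulac functions of $(\zeta,T)$. They converge to their values for $\lambda=0$ as $T\to\infty$.
\item $\cC(\zeta,\lambda)=\cC(\zeta,0)+\lambda\,\cJ+o(\lambda)$ as $(\zeta,\lambda)\to0$. Here $\cJ$ is the Cauchy data of the solution of the linearized equation at $u_0$ that is constant on $\{s=s_0\}$ and equals $\e^{-\kappa_0s}+O(\e^{-\kappa s})$.
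\item If $\zeta\to0$ and $\e^{-T}\leq r\to0$, then $r^{-1}N(\zeta,\lambda)$ subconverges to $C$ or to a dilate of $S_\pm$, smoothly on the regular part.
\end{enumerate}
\end{Pro}

\begin{proof}
{\bf Step 1: The two model operators.}
Set $\sigma=s+T$ and $S=S_\pm$, and extend $\sigma$ smoothly to all of $S$. After magnifying by $\e^T$, describe hypersurfaces near $S$ by moving along a transversal vector field that equals $\e^\sigma\nn$ on the end. Fix a cutoff function $\chi$ that is supported on the end and equals one near infinity, and a bump function $\chi_0\geq0$ supported where $\chi=0$. We look for a solution on $S\cap\{s\leq s_0\}$ with displacement $\chi u_\zeta+h$, so that $w=v+\chi u_\zeta+h$ on the end, and we require that
\begin{equation}\label{e:side}
 h\text{ is constant on }\{s=s_0\}\qquad\text{and}\qquad\int_S\chi_0\,h=0\,.
\end{equation}
We measure $h$ by $\|\e^{\kappa\sigma}h\|_{H^l}$, and errors in the same way in $H^{l-2}$. For $h=0$, the error is $O(\e^{c_0s}\e^{-\kappa_0\sigma})$, so its norm is at most $C\e^{(\kappa-\kappa_0)T}$.

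The following two operators are invertible for all weights near $\kappa$.

(I) The linearized operator on $S$, with the second condition in \eqref{e:side}. A Jacobi field that is $O(r^\gamma)$ with $\gamma<\gamma_+$ vanishes, by comparison with $\psi$. By duality, the operator is onto for weights above $\gamma_-$. Our weight $1-\kappa$ lies in $(\gamma_+,0)$, so the kernel is spanned by $\psi$. The side condition removes it.

(O) The linearization of \eqref{e:mse} at $u_\zeta$ on $\{s\leq s_0\}$, with the first condition in \eqref{e:side}. This is a small perturbation of $\cL$. For $\cL$, the two roots of each nonconstant mode lie on opposite sides of $-\kappa$, so that mode takes one boundary condition. Both roots of the constant mode lie below $-\kappa$, so it takes none.

\step{Step 2: Solving for complex $T$.}
Write $T=R+\theta$, where $R$ is large and real, $|\Re\theta|<1$ and $|\Im\theta|<\e^{cR}$. Fix a smooth function $\varphi$ that increases from $0$ to $1$ on $[-5,5]$, is constant elsewhere, and has $\varphi'\leq\frac14$. We use a real coordinate $\xi\leq R+s_0$ on the end of $S$ and set
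\[
 \sigma=\xi+\theta\,\varphi(\xi-R/2)\,,\qquad s=\sigma-T\,,\qquad\partial_s=(1+\theta\varphi')^{-1}\partial_\xi\,.
\]
Thus $\sigma$ is real before the middle of the neck, and $s$ is real after it. The equation is now posed on a fixed manifold and is holomorphic in $\theta$. For real $\theta$, it is a reparametrization of the original one.

To define the approximate solution, replace $v$ for $\xi\geq0.1R$, and $u_\zeta$ for $\xi\leq0.9R$, by long partial sums of their expansions, interpolating on unit intervals. These sums are entire functions, and they satisfy their equations to as high an order as we wish. Set $Y=R+|\theta|$. The error then has norm at most $Y^C\e^{-c_1R}$, where $C$ and $c_1>0$ do not depend on $c$.

We need a third model, namely $\cL$ with this $\partial_s$ on the whole cylinder. For the mode with eigenvalue $\Lambda$, its Green's function is built from the exponentials $\e^{(\gamma-1)(\sigma-\sigma')}$, whose size depends only on $\Re(\sigma-\sigma')$. After weighting, it is bounded by
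\[
 C\,(1+\Lambda)^{-1/2}\exp\big(-c_1(1+\Lambda)^{1/2}\,|\xi-\xi'|\big)\,.
\]
Young's inequality controls two derivatives along $\Gamma$, and the equation then controls the derivatives in $\xi$. Hence this model has an inverse of norm at most $Y^C$, for all weights near $\kappa$.

The linearized operator differs from the three models by at most $Y^C\e^{-c_1R}$ on $\{\xi\leq0.45R\}$, $\{0.1R\leq\xi\leq0.9R\}$ and $\{\xi\geq0.55R\}$, respectively. Take a partition of unity $\chi_i$ and cutoffs $\tilde\chi_i$ supported in these sets, with $\tilde\chi_i=1$ within $0.05R$ of the support of $\chi_i$. If $G_i$ are the three inverses, then $\sum\tilde\chi_iG_i\chi_i$ and $\sum\chi_iG_i\tilde\chi_i$ are right and left inverses up to an error $Y^C\e^{-c_1R}$. The commutator terms are this small because the $G_i$ are bounded for an interval of weights.

If $c$ is small, then the linearized operator therefore has an inverse of norm at most $Y^C$. The contraction mapping theorem gives a locally unique solution, holomorphic in $(\zeta,\theta)$. For real $\theta$, the inverse is uniformly bounded, and uniqueness shows that the solution depends only on $R+\theta$. In the notation of Step 1, it satisfies
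\begin{equation}\label{e:hbound}
 \|\e^{\kappa\sigma}h\|_{H^l}\leq C\,\e^{(\kappa-\kappa_0)T}\,,\qquad\text{that is,}\qquad\|\e^{\kappa s}h\|_{H^l}\leq C\,|\lambda|\,.
\end{equation}
This gives (3). By the identity theorem, the values of $\cC$ and of the area integral agree for different choices of $R$. They define bounded holomorphic functions for $T$ in some $\Omega_K$.

\step{Step 3: The expansion.}
By Lemma \ref{l:real}, it is enough to consider real $T$. Set $x=\e^s$ and $y=\e^{-\sigma}$, so that $xy=\e^{-T}$. Consider the families of functions that, up to $O(\e^{-NT})$ for every $N$, are finite sums of products of a polyhomogeneous function of $(s,\omega)$ and one on $S$. Taylor's formula shows that the equation preserves this class. Write $E=O(\alpha,\alpha')$ if $E$ is in the class and $y^{-\kappa}E$ is bounded by $x^\alpha y^{\alpha'}$ times a power of $T$. Fix $c>0$ so that $4c<\kappa_0-\kappa$ and (I) and (O) are invertible for weights within $2c$ of $\kappa$. The initial error is $O(4c,3c)$.

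Suppose that the error is $O(\alpha,\alpha-c)$ with $\alpha\geq4c$. Expand it as $y\to0$ and use $y=\e^{-T}/x$. Up to $O(\alpha,\alpha+c)$, it is a finite sum of terms
\[
 \chi\,\e^{-(\kappa+\alpha')T}\,T^j\,\e^{-\kappa s}F(s,\omega)\,,\qquad|\alpha'-\alpha|\leq c\,,
\]
where $F$ is polyhomogeneous and is $O(x^{\alpha-\alpha'})$ up to logarithms. Solve away each $\e^{-\kappa s}F$ using (O), and multiply by $\chi$. The correction is $O(\alpha,\alpha-c)$ and satisfies \eqref{e:side}. The linearized operator differs from (O) by $O(y^{3c})$, and $\chi$ differs from one only where $y$ is comparable to one. Hence the new error is $O(\alpha,\alpha+c)$. The same step with $x$ and $y$ exchanged, using (I) and a cutoff near $s=s_0$, improves this to $O(\alpha+2c,\alpha+c)$.

Repeating this gives approximate solutions in the class with error $O(\e^{-NT})$ for any $N$. By Step 2, the true solution differs from them by $O(\e^{-NT})$. Restricting to $s=s_0$, and integrating the area element term by term, gives the expansions in (1). The limits follow from \eqref{e:hbound}.

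\step{Step 4: The leading term.}
By \eqref{e:hbound}, the quotient $(\cC(\zeta,\lambda)-\cC(\zeta,0))/\lambda$ is bounded. Since it has an expansion, it converges in norm, uniformly in $\zeta$. For $\zeta=0$, we have $v/\lambda\to\e^{-\kappa_0s}$ on compact sets, while $\e^{\kappa s}h/\lambda$ is bounded in $H^l$. Thus the limit is the solution described in (2), which is unique by (O).
\end{proof}

\section{Comparison links}\label{s:links}

In this section, we attach the necks to the rest of $\Sigma$ and apply Theorem \ref{t:dulac}.

Let $p_1,\dots,p_k$ be the singular points of $\Sigma$ and $J$ its Jacobi operator. The numbers $\gamma_\pm$ depend only on $m$. From now on, fix $\gamma\in(\frac{2-m}{2},\gamma_+)$. Write nearby hypersurfaces over the regular part of $\Sigma$ as $(x+w\nn)/|x+w\nn|$, and let $\cE(w)$ be the $L^2(\Sigma)$ gradient of area. Its linearization at zero is $-J$.

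The interval $(\gamma_-,\gamma_+)$ contains no indicial root and is symmetric about $\frac{2-m}{2}$. For all weights in it, $J$ is therefore Fredholm, with the same space $\cK$ as both kernel and cokernel. Multiply a basis of $\cK$ by a cutoff function that is nonnegative, has compact support in the regular part, and is nonzero on each component. This gives $\eta=(\eta_1,\dots,\eta_d)$, whose pairing with $\cK$ is nondegenerate by unique continuation. It follows that
\begin{equation}\label{e:border}
 (v,\mu)\mapsto\Big(Jv+\mu\cdot\eta\,,\ \int_\Sigma\eta\,v\Big)
\end{equation}
is an isomorphism for these weights.

\begin{Pro}\label{p:links}
There exists $\ell$ so that, for each small $a\in\RR^d$, there are a closed hypersurface $X_a\subset\Sph^n$, possibly singular, and $\mu(a)\in\RR^d$ with the following properties.
\begin{enumerate}
\item $X_a$ is minimal away from the support of $\eta$. Over this support, it is the graph of a function $w$ with $\cE(w)=\mu(a)\cdot\eta$ and $\int\eta\,w=a$.
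\item Near $p_i$, $X_a$ is a rotation of some $N(\zeta_i,\lambda_i)$. As $a\to0$, the rotations tend to the identity, $\zeta_i,\lambda_i\to0$, and $X_a\to\Sigma$ smoothly on the regular part.
\item $\omega_\ell\big(|\Area(X_a)-\Area(\Sigma)|\big)\leq|\mu(a)|$.
\end{enumerate}
\end{Pro}

\begin{proof}
{\bf Step 1: The matching problem.}
Remove the pieces $\{s<s_0\}$ from $\Sigma$ to get $\Sigma'$. We can assume that they are far from the support of $\eta$. Let $A_i$ range over a complement in $\mathfrak{so}(n+1)$ of the infinitesimal rotations that fix $p_i$ and its tangent cone. Deform $\Sigma'$ by
\[
 x\mapsto\exp\Big(\sum\chi_i(x)A_i\Big)\frac{x+w\,W}{|x+w\,W|}\,.
\]
Here $\chi_i$ is a cutoff that equals one near the $i$-th boundary component. The transversal field $W$ equals $\nn$ away from the boundary, and near the boundary it is chosen so that $w$ gives the graph of $u_0+w$. Let $\cE(w,A)$ be the gradient of area with respect to $w$. We introduce extra unknowns $g_i\in\RR$ and consider the system
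\begin{equation}\label{e:system}
 \cE(w,A)=\mu\cdot\eta\,,\qquad\int\eta\,w=a\,,\qquad
 \big(u_0+w,\partial_s(u_0+w)\big)\big|_{s_0}=\cC_i(\zeta_i,\lambda_i)+g_i\,\cJ_i\,.
\end{equation}

We claim that its linearization in $(w,A,\zeta,g,\mu)$ at the origin is invertible. On the $i$-th removed piece, the variations of $\zeta_i$, $A_i$ and $g_i$ give Jacobi fields that are $O(r^{\gamma_+})$. After scaling, their boundary values converge as $s_0\to-\infty$ to the range of $\Pi$, the translation and rotation modes, and the constants, respectively. By (Q1), they give each boundary value exactly once. The Dirichlet problem on this piece is uniquely solvable with weight $\gamma$, so they give each Jacobi field of that weight exactly once. Thus the linearized problem is \eqref{e:border} with a prescribed jump in the Cauchy data across $\partial\Sigma'$. Subtracting a function on $\Sigma'$ removes the jump, and the claim follows.

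The implicit function theorem now solves \eqref{e:system}, continuously in $(a,\lambda)$. When $g=0$, the pieces fit together in $C^1$ and, hence, smoothly. By (2) in Proposition \ref{p:neck},
\[
 g+\lambda=O(|a|)+o(|\lambda|)\,.
\]
Therefore, $\lambda\mapsto\lambda+g(a,\lambda)$ maps a ball of radius $C|a|$ to itself. Brouwer's theorem gives a $\lambda$ with $g=0$. Choosing one for each $a$ gives (1) and (2).

\step{Step 2: The inequality.}
Fix which $\lambda_i$ are zero and the signs of the others; there are finitely many choices. By Proposition \ref{p:neck} and Lemma \ref{l:ift}, $g$ and the total area of the pieces are Dulac functions of $a$ and the $T_i$ with $\lambda_i\neq0$. Let $f$ be this area minus $\Area(\Sigma)$.

Along a real analytic curve in $\{g=0\}$, the first variation has no boundary terms. They cancel where the pieces meet, and they vanish at a conical point since the variation field is bounded. Hence $df=\mu\cdot\int\eta\,dw=\mu\cdot da$, and Theorem \ref{t:dulac} gives (3).
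\end{proof}

\section{Distance to the comparison cones and the discrete inequality}\label{s:dist}

In this section, we prove Theorem \ref{t:discrete}. We view $M$ in the cylinder $\RR\times\Sph^n$ by means of $(t,\vartheta)=(-\log|x|,x/|x|)$. If $\epsilon_*$ is small, then $M$ is the graph of a small function $w(t,\cdot)$ over a large compact set in the regular part of $\Sigma$. There, $|\partial_tw|\leq C|x^\perp|/|x|$.

Fix $j$ and set $a=\int\eta\,w(j,\cdot)$, $X=X_a$ and $\mu=\mu(a)$. Let $q_i$ be the center of the $i$-th neck of $X$, and define
\[
 \rho(\vartheta)=\min_i\,\big(\dist(\vartheta,q_i)+\e^{-T_i}\big)\,,
\]
where $\e^{-T_i}=0$ if $\lambda_i=0$, and $\rho=1$ if $\Sigma$ is smooth. By (3) in Proposition \ref{p:neck}, $X$ has bounded geometry on the scale $\rho$.

The next proposition shows that the distance from $M$ to $\RR\times X$ does not concentrate at the necks. For related estimates near cylinders, see \cite{Sz} and \cite{ESz}.

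\begin{Pro}\label{p:dist}
If $\epsilon_*$ is small, then $|\mu|\leq C\Delta_j$, and every $(t,\vartheta)\in M$ with $t\in I$ satisfies
\[
 \dist(\vartheta,X)\leq C\,\Delta_j\,\e^{|t-j|}\,\rho^\gamma(\vartheta)\,.
\]
\end{Pro}

\subsection{A Liouville lemma}

\begin{Lem}\label{l:liouville}
Let $S\subset\RR^{m+1}$ be $C$ or a dilate of $S_\pm$, and let $(x,y)$ be coordinates on $\RR^{m+1}\times\RR$.
\begin{enumerate}
\item A Jacobi field $v$ on the regular part of $S\times\RR$ with $|v|=O(|x|^\gamma)$ is zero.
\item An entire minimizing hypersurface on which the distance to $S\times\RR$ is $O(|x|^\gamma)$ is contained in $S\times\RR$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $v_0$ be $\psi$ on a leaf and $r^{\gamma_+}+r^{\gamma_-}$ on $C$. This is a positive Jacobi field, and $v/v_0\to0$ as $|x|$ tends to $0$ or $\infty$, uniformly in $y$. If $v\neq0$, then a limit of its translates in $y$ has a nonzero extremum of $v/v_0$. This contradicts the strong maximum principle and gives (1).

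Let $\lambda(x)$ be the coefficient of $r^{\gamma_+}$ for the leaf through $x$, with $\lambda=0$ on $C$. Since $\gamma<\gamma_+$, this continuous function tends to $\lambda(S)$ on the hypersurface as $|x|\to\infty$, uniformly in $y$. If it is not identically $\lambda(S)$, then a limit of translates touches $S'\times\RR$ from one side, where $S'\neq S$ is a leaf or $C$. By the strong maximum principle for minimizing hypersurfaces, \cite{S2}, the limit contains $S'\times\RR$. This contradicts the behavior at infinity.
\end{proof}

\subsection{The proof of Proposition \ref{p:dist}}

\begin{proof}[Proof of Proposition \ref{p:dist}]
Let $D$ be the least constant with $\dist(\vartheta,X)\leq D\,\e^{|t-j|}\rho^\gamma$ on $M$ for $t\in I$. Over the regular part of $\Sigma$, the difference $v$ of the graph functions of $M$ and $X$ satisfies a linear elliptic equation with smooth bounded coefficients and right-hand side $\mu\cdot\eta$. Testing this near $t=j$ gives $|\mu|\leq CD$. It remains to show that $D\leq C\Delta_j$.

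If not, then there is a sequence with $\epsilon_*\to0$ and $D/\Delta_j\to\infty$. Choose $(t',\vartheta')\in M$ where the defining inequality is sharp up to a factor of two, and set $D'=D\,\e^{|t'-j|}$. Note that $D'\to0$ since $M_t\to\bC$, $X\to\Sigma$ and $\gamma<0$. We have
\begin{equation}\label{e:blow}
 \dist(\vartheta,X)\leq D'\,\e^{|t-t'|}\rho^\gamma\qquad\text{and}\qquad\delta_i\leq\Delta_j\,\e^{|i-j|}=o(D')\,\e^{|i-t'|}\,.
\end{equation}
Since $\delta_i=1$ at the end points of $I$, their distance from $t'$ tends to infinity. There are two cases, after passing to a subsequence.

\step{Case 1: $\rho(\vartheta')$ stays away from zero.}
By \eqref{e:blow} and elliptic estimates, $v(t'+\cdot)/D'$ and $\mu/D'$ subconverge. The limit $v_\infty$ is nonzero and is $O(\rho^\gamma)$. By \eqref{e:mono} and \eqref{e:blow}, it is independent of $t$. Hence $Jv_\infty$ is in the span of the $\eta_i$. Since $\int\eta\,v$ vanishes at $t=j$, we get
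\[
 \Big|\int\eta\,v(t',\cdot)\Big|\leq C\sum_{|i-j|\leq|t'-j|+1}\delta_i\leq C\,\Delta_j\,\e^{|t'-j|}=o(D')\,.
\]
Thus $\int\eta\,v_\infty=0$. This contradicts the injectivity of \eqref{e:border} for a weight slightly below $\gamma$.

\step{Case 2: $\rho(\vartheta')\to0$.}
Dilate so that $t'=0$, and then magnify by $1/\rho(\vartheta')$ about the nearest $q_i$. The cone over $X$ converges to $S\times\RR$, with $S$ as in Lemma \ref{l:liouville}, and $M$ converges to an entire minimizing hypersurface $M_\infty$. Set $D''=D'\rho^{\gamma-1}(\vartheta')$. This is bounded, since the distance to $X$ is at most $C\rho$. After magnifying, the distance from $M$ to the cone over $X$ is at most $CD''|x|^\gamma$ on compact sets. It is at least $cD''$ at the chosen point, where $|x|$ is bounded.

If $D''$ stays away from zero, then $M_\infty$ contradicts (2) in Lemma \ref{l:liouville}. If $D''\to0$, then $M_\infty$ is contained in $S\times\RR$. Being a nonempty boundary, it equals $S\times\RR$ with multiplicity one. Therefore, $M$ is a graph over the cone over $X$ on compact subsets of the regular part, and the chosen points converge to a regular point. The graph functions divided by $D''$ converge to a nonzero Jacobi field. This contradicts (1) in Lemma \ref{l:liouville}.
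\end{proof}

\subsection{The proof of Theorem \ref{t:discrete}}

\begin{proof}[Proof of Theorem \ref{t:discrete}]
Since $\Theta$ is bounded for a minimizing boundary, we can assume that $\Delta=\Delta_j$ is small. In particular, $[j-2,j+2]\subset I$. We will show that
\begin{equation}\label{e:area}
 |\Theta(j)-\Area(X)|\leq C\,\Delta^2\,.
\end{equation}
Let $M'$ be the part of $M$ with $|t-j|<1$. The first variation and coarea formulas give
\[
 \int_{j-1}^{j+1}\Theta\,dt=\int_{M'}\Big(1-\frac{|x^\perp|^2}{|x|^2}\Big)|x|^{-n}\,.
\]
By \eqref{e:mono}, the area of $M'$ in the product metric on $\RR\times\Sph^n$ is thus $2\,\Theta(j)+O(\Delta^2)$.

Define $\rho_0$ by $\rho_0^{1-\gamma}=K\Delta$, where $K$ is large. On $\{\rho\geq\rho_0\}$, Proposition \ref{p:dist} puts $M$ within $C\rho/K$ of $\RR\times X$. A minimizing boundary in a thin slab is locally either empty or a single graph. By continuation from the region where $\rho$ is of order one, $M$ is a normal graph over this part of $\RR\times X$. Elliptic estimates and $|\mu|\leq C\Delta$ show that the graph function satisfies
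\[
 |v|+\rho\,|\nabla v|\leq C\,\Delta\,\rho^\gamma\,.
\]
The relative area element is $1+O(|H_X||v|+|\nabla v|^2+\rho^{-2}v^2)$. The mean curvature $H_X$ is $O(\Delta)$ and is supported where $\rho$ is of order one. Since $2\gamma-2>-m$, the integral of $\rho^{2\gamma-2}$ over $X$ is bounded. Hence the areas of $M'$ and $(j-1,j+1)\times X$ differ by $O(\Delta^2)$ on this region.

The remaining parts of both have area at most $C\rho_0^m$. This is at most $C\Delta^2$ since $m>2(1-\gamma)$, and \eqref{e:area} follows. Finally, $\omega_\ell$ is subadditive, so Propositions \ref{p:links} and \ref{p:dist} give
\[
 \omega_\ell\big(|\Theta(j)-\Area(\Sigma)|\big)\leq|\mu|+\omega_\ell(C\Delta^2)\leq C\,\Delta\,.\qedhere
\]
\end{proof}

\section{Uniqueness of tangent cones}\label{s:unique}

In this section, we sum the discrete inequality and prove the main theorem. Set $E=\Theta-\Area(\Sigma)$. The next lemma uses the inequality only at the scales where $\Delta_i=\delta_i$; a similar envelope argument appears in \cite{Lih}.

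\begin{Lem}\label{l:sum}
In the setting of Theorem \ref{t:discrete}, if $|E|\leq E_*\leq\frac12$ on $[t_1-2,t_2+2]$, then
\[
 \sum_{t_1<j<t_2}\delta_j\leq C\int_0^{E_*}\frac{dx}{\omega_\ell(x)}+C\sqrt{E_*}\,\log\frac1{E_*}\,.
\]
\end{Lem}

\begin{proof}
For each $j$, choose $i$ with $\Delta_j=\e^{-|i-j|}\delta_i$. Then $\Delta_i\leq\e^{|i-j|}\Delta_j=\delta_i$, so $\Delta_i=\delta_i$.

If $i$ is an end point, then $\delta_j\leq\min\{\sqrt{2E_*},\e^{-|i-j|}\}$. These $j$ contribute at most the second term. Since $\delta_j\leq\Delta_j$, the others contribute at most $C\sum\delta_i$, summed over the interior $i$ with $\Delta_i=\delta_i$. For such an $i$, Theorem \ref{t:discrete} gives
\[
 \omega_\ell(|x|)\leq\omega_\ell(|E(i)|)+\omega_\ell(\delta_i^2)\leq C\,\delta_i
\]
on the interval $[E(i+2),E(i-2)]$, which has length $\delta_i^2$. Hence $\delta_i$ is at most $C$ times the integral of $1/\omega_\ell(|x|)$ over this interval. The intervals have bounded overlap since $E$ is monotone.
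\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\bC$ be a tangent cone at the origin with quadratic singularities. Then $E(t)\to0$ as $t\to\infty$. The normal velocity of $M_t$ is $x^\perp$, so \eqref{e:mono} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:move}
 d(M_j,M_t)\leq C\,\big(\Theta(j-2)-\Theta(j+2)\big)^{1/2}\qquad\text{for }|t-j|\leq1\,.
\end{equation}
Given $\epsilon\in(0,\epsilon_*)$, choose a large integer $t_1$ with $d(M_{t_1},\bC)<\epsilon/2$. Suppose that $d(M_t,\bC)\leq\epsilon$ on $[t_1,t_2]$ for an integer $t_2\geq t_1$. By Lemma \ref{l:sum} and \eqref{e:move}, we have $d(M_t,M_{t_1})<\epsilon/2$ on $[t_1,t_2+1]$, provided that $t_1$ was large enough independently of $t_2$. By induction, $d(M_t,\bC)\leq\epsilon$ for all $t\geq t_1$. Since $\epsilon$ is arbitrary, $M_t\to\bC$.

Lemma \ref{l:sum} does not depend on the sign of $E$, so the same argument applies as $t\to-\infty$.
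\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nine}]
Away from the vertex, a tangent cone to a minimizing cone in $\RR^9$ is the product of a line and a minimizing cone in $\RR^8$. The statements about uniqueness therefore follow from Theorem \ref{t:main}. If $M$ is a minimizing cone close to $\bC$, then $\delta_j=0$ in the interior of $I$. Letting $I$ exhaust $\RR$ in Theorem \ref{t:discrete} shows that $M$ and $\bC$ have the same density. Under the stated hypothesis, the density is thus locally constant on the compact space of minimizing cones in $\RR^9$.
\end{proof}

\appendix

\section{Two facts about Dulac functions}

In this appendix, the values and the parameter $a$ may lie in Banach spaces.

\begin{Lem}\label{l:real}
Let $F(a,T)$ be bounded and holomorphic on $\{|a|<1/K\}\times\Omega_K$, and real at real points. If $F$ has the expansions \eqref{e:dulac} for real $T$, uniformly in complex $a$, then it is a Dulac function.
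\end{Lem}

\begin{proof}
Fix $N$. After increasing $K$, the remainder in \eqref{e:dulac} is bounded on $\Omega_K$. For large $C$, the map $T=z+C\log(2+z)+C$ takes the right half-plane into $\Omega_K$. Its image contains some $\Omega_{K'}$ on which $\Re z\geq\frac12\Re T$. Applying \eqref{e:PL} to linear functionals of the remainder shows that it is $O(|\e^{-NT/2}|)$ there.
\end{proof}

\begin{Lem}\label{l:ift}
Let $G(y,a,T)$ be a Dulac function, with $(y,a)$ as the parameter.
\begin{enumerate}
\item If $y(a,T)$ is a Dulac function that tends to zero at $(0,\infty)$, then $G(y(a,T),a,T)$ is a Dulac function.
\item If $G$ tends to zero and $\partial_yG$ tends to an isomorphism at $(0,0,\infty)$, then the small solution $y(a,T)$ of $G=0$ is a Dulac function.
\end{enumerate}
\end{Lem}

\begin{proof}
We use induction on the number of $T_i$'s. By the Cauchy estimate, derivatives in $y$ of Dulac functions are Dulac functions. Fix $i$, and let the subscript $0$ denote the first term in \eqref{e:dulac}. For (1), expand $G$ in $T_i$ and apply Taylor's formula to the coefficients about $y_0$, using $y-y_0=O(|\e^{-cT_i}|)$.

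For (2), the contraction mapping theorem gives a bounded holomorphic solution $y$. By induction, the solution $y_0$ of $G_0=0$ is a Dulac function. Starting from $y_0$, iterate
\[
 \tilde y\mapsto\tilde y-\big(\partial_yG_0(y_0)\big)^{-1}G(\tilde y)\,.
\]
Each iterate is a Dulac function by (1), and each step reduces the distance to $y$ by a factor $O(|\e^{-cT_i}|)$. This gives \eqref{e:dulac} for $y$.
\end{proof}

\end{document}
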